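\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\gm}{\mathsf{gm}}
\newcommand{\Chow}{\mathsf{Chow}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
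\newcommand{\unit}{\mathbf{1}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{On the closed points of the spectrum of motives, and a motive without realisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic zero. We prove that the tt-ideal of $\DM_\gm(k;\F_2)$ generated by any Chow motive is the annihilator of a single geometric motive. It follows that every prime tensor ideal of Chow motives is cut out by a closed point of the Balmer spectrum. As an application, we construct a nonzero motive which is killed by every tt-functor to a semisimple category, to a tt-field, or to the derived category of a commutative ring. Hence no family of such functors is conservative on Voevodsky's category with integral coefficients. Finally, we show that every higher Verlinde category $\Ver_{2^n}$ must occur in any conservative family of realisations with values in abelian tensor categories in which the Tate motive is trivial.
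\end{abstract}

\maketitle

{\small\textbf{MSC Subject Classification:} \texttt{14C15, 14F42, 18G80, 18M20}}

\section{Introduction}

A motive is usually studied through its realisations. These are tensor-triangulated (`tt-') functors from Voevodsky's category $\DM_\gm(k)$ to categories in which one can compute, such as the derived category of a ring. One would like to have enough of them to detect every nonzero motive. In terms of the Balmer spectrum $\Spc(\DM_\gm(k))$ of \cite{Bal05}, the task is to find the closed points and to attach a manageable realisation to each one. This is one of the main reasons for studying the spectrum; see \cite[\S2.3]{Spa26} and the introduction of \cite{DT26}.

With finite or integral coefficients the topological realisations do not suffice, since they invert the class $\tau\in H^{0,1}(k;\F_2)$. Vishik's isotropic realisations \cite{Vis22,Vis24} supply a large family of a different kind, with values in the isotropic categories of flexible fields. These categories map conservatively to semisimple ones, and Sparks \cite{Spa26} proved that their Artin--Tate parts mod $2$ have one-point spectra. Isotropic functors are jointly conservative on the motives generated by quadrics \cite{Bac17} and, more generally, on mixed initial motives \cite{DT26}. They are not conservative on all motives \cite[Ex.~2.13]{Vis22}. For instance, the middle part of the mod $2$ motive of an elliptic curve without complex multiplication is numerically trivial over every field. Betti cohomology does see this motive, so one may still hope that the known realisations, together with others yet to be found, form a conservative family.

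We show that this is impossible.

\begin{hypothesis}
All base fields in this paper have characteristic zero. No flexibility is assumed; $k$ may be $\Q$ or $\mathbb{C}$.
\end{hypothesis}

\begin{theorem}[Theorem~\ref{thm:invisible}]\label{intro:A}
Let $R$ be $\F_2$ or $\Z$. There is a nonzero motive $M\in\DM_\gm(k;R)$ such that $\Phi(M)=0$ for every tt-functor $\Phi$ from $\DM_\gm(k;R)$ to a category of one of the following kinds: a semisimple tt-category; a tt-field; the derived category of a commutative ring, of an algebraic stack or of a Tannakian category; the category of spectra; the isotropic motivic category of a flexible field.
\end{theorem}

So $M$ has no cohomology in any theory with coefficients in a field, of any characteristic, that is given by a tt-functor. The obstruction comes from the higher Verlinde categories $\Ver_{2^n}$ of \cite{BE19,BEO23,Cou21}. For $n\geq2$ these are symmetric tensor categories which have no fibre functor to vector spaces. Every level of this hierarchy is needed.

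\begin{theorem}[Theorem~\ref{thm:verlinde}]\label{intro:B}
For every $n\geq2$ there is a nonzero motive $M_n\in\DM_\gm(k;\F_2)$ with the following property. Let $\mathcal{A}$ be a symmetric tensor category over an algebraically closed field of characteristic $2$, and let $\Phi:\DM_\gm(k;\F_2)\to\D^b(\mathcal{A})$ be a tt-functor taking the Tate motive to a shift of the unit. If $\Phi(M_n)\neq0$, then $\mathcal{A}$ contains $\Ver_{2^n}$ as a tensor subcategory.
\end{theorem}

Both results follow from a structure theorem for the whole category of geometric motives. We write $\ideal{N}$ for the tt-ideal generated by $N$.

\begin{theorem}[Theorem~\ref{thm:annihilator}]\label{intro:C}
For every Chow motive $N$ over $k$ with $\F_2$-coefficients there is a motive $K_N\in\DM_\gm(k;\F_2)$ such that, for all $M\in\DM_\gm(k;\F_2)$,
\[K_N\otimes M=0\iff M\in\ideal{N}.\]
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:closed}]\label{intro:D}
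Every prime tensor ideal of $\Chow(k;\F_2)$ has the form $\cP\cap\Chow(k;\F_2)$ for a closed point $\cP$ of $\Spc(\DM_\gm(k;\F_2))$. Every point of the spectrum specialises to a closed point containing the same Chow motives.
\end{theorem}

The spectra of Tate and Artin--Tate motives with $\F_p$-coefficients were recently determined by Schemeil and Sparks \cite{SS26}. For the full category, the closest earlier result is Vishik's theorem that the isotropic points of $\Spc(\DM_\gm(k;\F_2))$ are closed \cite[Thm.~3.7]{Vis25a}. Those points lie over the ideals of motives which are numerically trivial over a given field extension. Theorem~\ref{intro:D} produces closed points over all prime ideals.

The proof of Theorem~\ref{intro:C} is isotropic in nature, even when $k$ is algebraically closed. In Section~\ref{sec:quadric} we find a quadric $Q$ over a rational function field $F/k$ such that killing $M(Q)$ has the same effect on Chow motives over $k$ as killing $N$. The geometry there is adapted from Vishik's proof of the isotropy conjecture \cite{Vis24}, with the ideal generated by $N$ replacing numerical equivalence. For the use of generic quadrics, compare \cite{CTL,Vis25b}. In Section~\ref{sec:koszul} we construct a motive which vanishes wherever $Q$ is isotropic. It stands in for the reduced Rost motive of a Pfister quadric, and is obtained from an idempotent of the kind introduced by J.~Smith in stable homotopy theory \cite{HS98,Rav92}. In Section~\ref{sec:ann} we push this motive forward to $k$. The last two sections apply the result to tensor powers of an elliptic curve.

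Our use of quadrics confines us to the prime $2$, and we do not prove the analogous statements at odd primes. The integral motive of Theorem~\ref{intro:A} is killed by $2$, so it has no bearing on the conservativity conjecture with rational coefficients.

\section{Preliminaries}

\subsection*{Notation}
We write $\cK(k)=\DM_\gm(k;\F_2)$ and $\Chow(k)=\Chow(k;\F_2)$, and $\Ch$ denotes Chow groups modulo $2$. The unit motive is $T$, and $M\{i\}=M(i)[2i]$. A tt-functor is an exact symmetric monoidal functor.

\subsection{Ideals and weights}
The category $\cK(k)$ is rigid and idempotent complete, and it has a stably symmetric monoidal $\infty$-categorical enhancement. It carries the bounded Chow weight structure, whose heart is $\Chow(k)$. The weight complex functor
\[t:\cK(k)\longrightarrow\K^b(\Chow(k))\]
is a tt-functor \cite{Sos19,Aok20}. We number weights cohomologically. A motive $M$ has weights in $[a,b]$ if and only if $t(M)$ is equivalent to a complex concentrated in these degrees \cite[Thm.~3.3.1]{Bon10}.

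By duality, a tensor ideal $I$ of morphisms in $\Chow(k)$ is determined by the groups
\[I(Y)=\bigoplus_i I(T\{i\},M(Y))\subseteq\Ch(Y),\]
for $Y$ smooth and projective. These are stable under correspondences. The ideal $(u)$ generated by a homogeneous class $u\in\Ch(X)$ is given by
\begin{equation}\label{eq:principal}
(u)(Y)=\mathrm{pr}_{Y*}\big(\mathrm{pr}_X^*u\cdot\Ch(X\times Y)\big).
\end{equation}

For a Chow motive $N$, let $I_N$ be the ideal of morphisms which factor through $N\otimes B$ for some Chow motive $B$. If $N$ is a Tate twist of the summand of $M(X)$ defined by a projector $\pi\in\Ch(X\times X)$, then $I_N=(\pi)$. The fundamental class of $X$ and the diagonal of $X\times X$ are push-forwards of one another, so
\begin{equation}\label{eq:norm}
I_{M(X)}(Y)=\im\big(\Ch(X\times Y)\to\Ch(Y)\big).
\end{equation}
We denote by
\[t_N:\cK(k)\longrightarrow\K^b\big((\Chow(k)/I_N)^\natural\big)\]
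the tt-functor induced by $t$, where $\natural$ stands for idempotent completion. The next lemma is a standard consequence of the theory of weights; compare \cite[\S8.1]{Bon10}.

\begin{lemma}\label{lem:weights}
The kernel of $t_N$ is $\ideal{N}$. A Chow motive $A$ lies in $\ideal{N}$ if and only if it is a direct summand of $N\otimes N^\vee\otimes A$.
\end{lemma}
\begin{proof}
Clearly $t_N$ kills $\ideal{N}$. Suppose that $t_N(M)=0$ and that $M$ has weights in $[a,b]$. We use induction on $b-a$. If $a=b$, then $M$ is a shift of a Chow motive whose identity lies in $I_N$, that is, of a summand of some $N\otimes B$.

If $a<b$, choose a weight decomposition $A[-b]\to M\to M'$, with $A$ a Chow motive and $M'$ of weights in $[a,b-1]$. Then $t(M)$ is a complex ending in a differential $d:A'\to A$. It is contractible modulo $I_N$, so $\id_A=ds+vu$ for some $s$, $u$ and $v:N\otimes B\to A$. Let $M_1$ be the cone of
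\[(N\otimes B)[-b]\xrightarrow{\ v\ }A[-b]\longrightarrow M.\]
The last differential $(d,v)$ of $t(M_1)$ is a split epimorphism, so $M_1$ has weights in $[a,b-1]$. As $t_N(M_1)=0$, induction gives $M_1\in\ideal{N}$. Hence $M\in\ideal{N}$.

In particular, a Chow motive $A\in\ideal{N}$ is a summand of some $N\otimes B$. The map $\ev\otimes\id_A:N\otimes N^\vee\otimes A\to A$ is a split epimorphism for $A=N$, and therefore for all such summands. The converse is clear.
\end{proof}

\subsection{Motives over a base}\label{sec:base}
Let $p:S\to\Spec(k)$ be smooth and of finite type, and let $\cK(S)$ be the category of compact objects of $\DM(S;\F_2)$. We use the following properties from \cite{CD15,CD19}.
\begin{enumerate}
\item The functor $p^*$ has a left adjoint $p_\sharp:\cK(S)\to\cK(k)$. It takes the unit to $M(S)$, and $p_\sharp(K\otimes p^*M)\simeq p_\sharp(K)\otimes M$.
\item If $S$ is irreducible, the tensor category $\cK(k(S))$ is the $2$-colimit of the categories $\cK(U)$ over the nonempty open subsets $U\subseteq S$.
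\item An object of $\cK(S)$ which vanishes on a smooth closed subscheme and on its complement is zero.
\end{enumerate}
By (2), (3) and a stratification with smooth strata, an object of $\cK(S)$ which vanishes over every residue field is zero. Together with (1) this gives, for $M\in\cK(k)$,
\begin{equation}\label{eq:pointwise}
M_{k(s)}=0\text{ for all }s\in S\quad\Longrightarrow\quad M\otimes M(S)=0.
\end{equation}

\subsection{The Balmer spectrum}\label{sec:balmer}
We need three facts from \cite[\S2]{Bal05}. A $\otimes$-multiplicative family of nonzero objects is disjoint from some prime tt-ideal. The specialisations of a prime $\cP$ are the primes contained in $\cP$, so the closed points are the minimal primes. Every prime contains a minimal one. Thus a multiplicative family of nonzero objects is disjoint from some closed point. Note also that a rigid category has no nonzero $\otimes$-nilpotent objects, since $X$ is a summand of $X\otimes X\otimes X^\vee$.

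\section{Replacing a Chow motive by a quadric}\label{sec:quadric}

Chow groups do not change under a purely transcendental extension $F/k$. We therefore identify $\Ch(Y_F)$ with $\Ch(Y)$, and regard $\Chow(k)$ as a full subcategory of $\Chow(F)$. This section is devoted to the following statement.

\begin{prop}\label{prop:quadric}
Let $N\in\Chow(k)$ be nonzero, with $\ideal{N}\neq\cK(k)$. There are a rational function field $F=k(t_1,\dots,t_l)$ and a smooth anisotropic quadric $Q$ over $F$ of positive dimension such that
\[I_{M(Q)}(Y_F)=I_N(Y)\]
for every smooth projective $Y$ over $k$. In particular, $N_F\in\ideal{M(Q)}$, and the functor
\[\Chow(k)/I_N\longrightarrow\Chow(F)/I_{M(Q)}\]
is fully faithful.
\end{prop}

Up to a Tate twist, $N$ is defined by a projector $\pi\in\Ch_d(X\times X)$, where $X$ is smooth and projective of pure dimension $d$. Put $I=I_N=(\pi)$. We first choose a good representative of $\pi$.

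\begin{lemma}\label{lem:representative}
There are a smooth projective $W$ of pure dimension $d$ and a morphism $f:W\to X\times X$ such that $f_*[W]=\pi$, and $f_*(c)\in I(X\times X)$ for every polynomial $c$ in the Chern classes of $T_W$.
\end{lemma}
\begin{proof}
Let $\Omega$ be algebraic cobordism \cite{LM07}. Let $b=(b_1,b_2,\dots)$ be variables with $|b_i|=i$. Write $c_b$ for the multiplicative characteristic class whose value on a line bundle with first Chern class $z$ is $1+b_1z+b_2z^2+\cdots$. The total Landweber--Novikov operation, followed by reduction to $\Ch$, gives ring homomorphisms
\[S:\Omega(Y)\to\Ch(Y)[b],\qquad [g:Z\to Y]\mapsto g_*c_b(g^*T_Y-T_Z),\]
which commute with pull-backs \cite[Ex.~4.1.25]{LM07}. The formula shows that
\[S(p_*z)=p_*\big(S(z)\,c_b(-T_p)\big)\]
for a smooth projective morphism $p$. Consequently
\[\Theta(x)=S(x)\cdot\mathrm{pr}_2^*\,c_b(-T_X)\]
respects composition of correspondences. It defines a ring homomorphism from $\Omega_d(X\times X)$ to
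\[\mathcal{R}=\bigoplus_\alpha\Ch_{d-|\alpha|}(X\times X)\,b^\alpha.\]

The terms with $\alpha\neq0$ form an ideal $\mathfrak{n}\subset\mathcal{R}$ with $\mathfrak{n}^{d+1}=0$. Lift $\pi$ to $x\in\Omega_d(X\times X)$. Then $\Theta(x)\in\pi+\mathfrak{n}$. So $y=x^{\circ(d+1)}$ is again a lift of $\pi$, and $\Theta(y)\in\mathcal{R}\pi\mathcal{R}$. All coefficients of $\Theta(y)$, and hence of $S(y)$, therefore lie in $I(X\times X)$.

Write $y=[W_+]-[W_-]$ and put $W=W_+\sqcup W_-$. Signs are irrelevant modulo $2$, so $f_*[W]=\pi$, and the coefficients of
\[f_*c_b(-T_W)=S(y)\,c_b(-T_{X\times X})\]
lie in $I(X\times X)$. The coefficients of $c_b(-T_W)$ span the ring generated by the Chern classes of $T_W$, which proves the lemma.
\end{proof}

The next lemma follows the construction in \cite[\S4]{Vis24}. We use repeatedly that twisting a vector bundle by the square of a line bundle does not change its Chern classes in $\Ch$.

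\begin{lemma}\label{lem:euler}
The ideal $I$ is generated by the top Chern class of a globally generated vector bundle on a smooth projective $k$-scheme.
\end{lemma}
\begin{proof}
Take $W$ as in Lemma~\ref{lem:representative}. Choose a line bundle $H$ on $W$ such that $H^2$ is very ample and $T_W\otimes H^2$ is globally generated. We obtain an embedding $W\to\PP^a$, and a morphism from $W$ to a Grassmannian $G$ under which the universal quotient bundle $\mathcal{U}$ pulls back to $T_W\otimes H^2$. Together with $f$, these embed $W$ in
\[Y_1=X\times X\times G\times\PP^a,\]
say in codimension $r$. We have $\Ch(Y_1)=\Ch(X\times X)\otimes\Ch(G\times\PP^a)$, and the intersection pairing on the second factor is perfect. The components of $[W]$ are therefore of the form $f_*(c)$, with $c$ pulled back from $G\times\PP^a$. Each such $c$ is a polynomial in the Chern classes of $T_W$, so $[W]\in I(Y_1)$. Since $[W]$ pushes forward to $\pi$, it generates $I$.

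Choose $2^s>d$, and let $\mathcal{V}=T_{Y_1}\oplus\mathcal{U}^{\oplus(2^s-1)}$, of rank $\rho\geq r$. As $c(T_W)^{2^s}=1$, the bundle $\mathcal{V}|_W$ has the same Chern classes as the normal bundle of $W$. Now embed $W$ in $Y_2=Y_1\times\PP^{\rho+1-r}$ using a rational point of the last factor. Its class still generates $I$. Its normal bundle $\mathcal{N}$ has rank $\rho+1$, and $c(\mathcal{N})=c(\mathcal{V}|_W)$.

Let $\varepsilon:\widetilde{Y}\to Y_2$ be the blow-up along $W$, with exceptional divisor $j:E\to\widetilde{Y}$. The key formula \cite[Prop.~6.7(a)]{Ful98} gives, modulo $2$,
\[\varepsilon^*[W]=j_*c_\rho\big(\mathcal{N}/\mathcal{O}(-1)\big)
=\sum_{i=0}^{\rho}c_i(\mathcal{V})\,[E]^{\rho+1-i}
=c_{\rho+1}\big((\mathcal{V}\oplus\mathcal{O})\otimes\mathcal{O}(E)\big).\]
This class generates $I$, because $\varepsilon_*\varepsilon^*=\id$. Twisting the last bundle by a large even power of an ample line bundle makes it globally generated.
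\end{proof}

\begin{lemma}\label{lem:generic}
Let $\mathcal{E}$ be a vector bundle on a smooth projective scheme $P$ over a field $L$. Let $\Lambda\subseteq H^0(P,\mathcal{E})$ be a subspace whose sections vanish on a closed subset $B$ and generate $\mathcal{E}$ outside $B$. Regard $\Lambda$ as an affine space with function field $L'$, and let $Z\subseteq P_{L'}$ be the zero scheme of the generic section. For every smooth projective $Y$ over $L$, the image of $\Ch(Z\times Y_{L'})$ in $\Ch(P\times Y)$ is
\[c_{\mathrm{top}}(\mathcal{E})\cdot\Ch(P\times Y)+\im\Ch(B\times Y).\]
\end{lemma}
\begin{proof}
Let $\mathcal{Z}\subseteq P\times\Lambda$ be the universal zero scheme. Taking closures shows that $\Ch(\mathcal{Z}\times Y)\to\Ch(Z\times Y_{L'})$ is surjective. So we must compute the image of $\Ch(\mathcal{Z}\times Y)$ in $\Ch(P\times\Lambda\times Y)=\Ch(P\times Y)$.

Over $B$, the underlying set of $\mathcal{Z}$ is $B\times\Lambda$. The classes supported there contribute exactly the second summand. The open complement $\mathcal{Z}^\circ$ is a vector bundle over $P\setminus B$, so every class on $\mathcal{Z}^\circ\times Y$ is pulled back from some $z\in\Ch(P\times Y)$. Apply the localised top Chern class of the universal section \cite[\S14.1]{Ful98} to $z\times[\Lambda]$. The result is a class on $\mathcal{Z}\times Y$ which restricts to the given class on $\mathcal{Z}^\circ\times Y$ and has image $c_{\mathrm{top}}(\mathcal{E})\cdot z$. The localisation sequence completes the proof.
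\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadric}]
Apply Lemma~\ref{lem:generic} to the bundle of Lemma~\ref{lem:euler}, with $B$ empty, and push forward to $Y$. By \eqref{eq:principal}, we obtain a projective scheme $Z$ over a rational function field $F_1/k$ such that
\[\im\big(\Ch(Z\times Y_{F_1})\to\Ch(Y)\big)=I(Y)\]
for all smooth projective $Y$ over $k$.

After a Veronese embedding followed by a linear one, $Z$ is a proper closed subset of $\PP^n_{F_1}$, with $n\geq2$, which is cut out by quadrics. Let $Q\subset\PP^n_F$ be the generic quadric containing $Z$. The field $F$ is rational over $F_1$, hence over $k$. Apply Lemma~\ref{lem:generic} again, with $\mathcal{E}=\mathcal{O}(2)$ and $B=Z$. Since $c_1(\mathcal{O}(2))=0$, the image of $\Ch(Q\times Y_F)$ in $\Ch(Y)$ is also $I(Y)$.

The ideal $I$ is proper, so $I(\Spec k)=0$. Thus $Q$ has no rational point, and its quadratic form is anisotropic. In particular $Q$ is smooth. The assertion now follows from \eqref{eq:norm}.
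\end{proof}

\section{A motive supported where a quadric is anisotropic}\label{sec:koszul}

We shall attach to a quadric a motive whose number of Tate cells drops when the quadric acquires a point. A suitable idempotent turns this drop into a vanishing statement.

\subsection{Counting cells}
Let $m\geq1$ and $\nu=m(m+1)/2$, and let $y\in\Z[\Sigma_\nu]$ be a Young symmetriser for the partition $(m,m-1,\dots,1)$. Then $y^2=hy$, where $h$ is the product of the hook lengths. These are all odd. So $y/h$ is an idempotent of $\Z_{(2)}[\Sigma_\nu]$, and it reduces to an idempotent $e_m\in\F_2[\Sigma_\nu]$. For an object $X$ of an idempotent complete $\F_2$-linear symmetric monoidal category, put
\[S_m(X)=e_m\cdot X^{\otimes\nu}.\]
This construction commutes with additive symmetric monoidal functors.

The rank of $y/h$ on $(\Z_{(2)}^r)^{\otimes\nu}$ can be computed over $\Q$. It follows that $S_m(\F_2^r)\neq0$ if and only if $r\geq m$. Now let $X$ be a direct sum of $r$ Tate motives $T(a)[b]$. Tate motives mod $2$ have no nontrivial automorphisms, so $\Sigma_\nu$ acts on $X^{\otimes\nu}$ by the same permutation matrices as on $(\F_2^r)^{\otimes\nu}$. Hence $S_m(X)$ is zero if $r<m$, and is a nonempty sum of Tate motives if $r\geq m$.

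\begin{lemma}\label{lem:cells}
Let $X'\to X\to X''$ be a cofibre sequence in an idempotent complete, $\F_2$-linear, stably symmetric monoidal $\infty$-category. If $S_m(X'\oplus X'')=0$, then $S_m(X)=0$.
\end{lemma}
\begin{proof}
The two-step filtration of $X$ induces a finite $\Sigma_\nu$-equivariant filtration of $X^{\otimes\nu}$, with associated graded object $(X'\oplus X'')^{\otimes\nu}$. Applying $\Hom(Y,-)$ gives exact sequences of $\F_2[\Sigma_\nu]$-modules, and multiplication by $e_m$ is an exact functor on such modules. By induction along the filtration, $e_m\Hom(Y,X^{\otimes\nu})=0$ for every $Y$.
\end{proof}

\subsection{The construction}
Let $i:Q\to P=\PP^n_F$ be a smooth quadric over a field $F$, with $n\geq2$. The composite
\[M(P)\{-1\}\xrightarrow{\ i^*\ }M(Q)\xrightarrow{\ i_*\ }M(P)\]
is multiplication by $c_1(\mathcal{O}(2))=0$. Choose an extension $g:\cone(i^*)\to M(P)$ of $i_*$, and define
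\[D=\cone(g),\qquad \mathrm{Kos}(Q)=S_{2n+2}(D)\in\cK(F).\]
Any choice of $g$ will do.

\begin{prop}\label{prop:koszul}
\leavevmode
\begin{enumerate}
\item $\mathrm{Kos}(Q)\otimes M(Q)=0$.
\item The complex $t_{M(Q)}(\mathrm{Kos}(Q))$ has a direct summand of the form $T\{a\}[b]$.
\end{enumerate}
\end{prop}
\begin{proof}
We start with (2). The functor $t_{M(Q)}$ takes $g$ to a map $M(P)\{-1\}[1]\to M(P)$ between complexes concentrated in different degrees. This map is zero, so
\[t_{M(Q)}(D)\simeq M(P)\oplus M(P)\{-1\}[2].\]
This is a sum of $2n+2$ Tate motives, and (2) follows.

For (1), write $K=\mathrm{Kos}(Q)$. By \eqref{eq:pointwise} it is enough to prove that $K_L=0$ for every extension $L/F$ over which $Q$ is isotropic. We argue along the splitting tower, as in \cite{Bac17}, by descending induction on the Witt index $w\geq1$ of $Q_L$.

Let $Q'$ be the quadric of the anisotropic kernel. It has dimension $n-1-2w$, and is empty if this number is negative. Rost's decomposition (see \cite{EKM08}) reads
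\[M(Q_L)\simeq R\oplus M(Q')\{w\},\]
where $R$ is a sum of $2w$ pure Tate motives. The components of $i^*$ and $i_*$ involving $R$ are morphisms
\[M(P)\{-1\}\xrightarrow{\ \alpha\ }R\xrightarrow{\ \beta\ }M(P)\]
between pure Tate motives. We treat them as maps of graded $\F_2$-vector spaces.

We claim that this sequence is exact at $R$, and that both maps have rank $w$. Since $i_*i^*=0$, the map $\beta\alpha$ factors through $M(Q')\{w\}$. Its matrix entries are thus degrees of zero-cycles on $Q'$, and they vanish by Springer's theorem. For $0\leq j<w$, let $l_j$ be the class of a $j$-dimensional linear subspace of $Q_L$. As a morphism $T\{j\}\to M(Q_L)$ it factors through $R$, because $\Ch_{j-w}(Q')=0$. As a morphism $M(Q_L)\to T\{n-1-j\}$ it also factors through $R$, because $n-1-j-w>n-1-2w$. Both $i_*\circ l_j$ and $l_j\circ i^*$ are given by the class of a linear subspace of $P$, so they are nonzero. Hence $\alpha$ and $\beta$ have rank at least $w$. Since $\beta\alpha=0$ and $R$ has rank $2w$, the claim follows.

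Now pass to $(\cK(L)/\ideal{M(Q')})^\natural$. There
\[\cone(i^*)\simeq\ker(\alpha)[1]\oplus\coker(\alpha),\]
and $g$ restricts on $\coker(\alpha)$ to the split monomorphism induced by $\beta$. Cancelling this summand gives a cofibre sequence
\[\coker(\beta)\longrightarrow D_L\longrightarrow\ker(\alpha)[2].\]
Each outer term is a sum of $n+1-w$ Tate motives. As $2(n+1-w)<2n+2$, Lemma~\ref{lem:cells} shows that $K_L$ vanishes in the quotient. That is, $K_L\in\ideal{M(Q')}$.

If $Q'$ is empty, this says that $K_L=0$. Otherwise, the Witt index of $Q$ exceeds $w$ over every residue field of $Q'$. The inductive hypothesis and \eqref{eq:pointwise} then give $K_L\otimes M(Q')=0$. So $K_L\otimes K_L=0$, and $K_L=0$ by rigidity.
\end{proof}

\section{Annihilators and closed points}\label{sec:ann}

\begin{theorem}\label{thm:annihilator}
For every $N\in\Chow(k)$ there is $K_N\in\cK(k)$ such that
\[\{M\in\cK(k)\mid K_N\otimes M=0\}=\ideal{N}.\]
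\end{theorem}
\begin{proof}
Take $K_N=T$ if $N=0$, and $K_N=0$ if $\ideal{N}=\cK(k)$. Otherwise, choose $F=k(t_1,\dots,t_l)$ and $Q$ as in Proposition~\ref{prop:quadric}. Since $N_F\in\ideal{M(Q)}$, Proposition~\ref{prop:koszul}(1) gives $\mathrm{Kos}(Q)\otimes N_F=0$.

By Section~\ref{sec:base}(2), the motive $\mathrm{Kos}(Q)$, its duality data and this vanishing all extend over a nonempty open subset $U\subseteq\mathbb{A}^l_k$. Let $p:U\to\Spec(k)$ be the structure map. We obtain a dualisable object $K_U\in\cK(U)$ with generic fibre $\mathrm{Kos}(Q)$ and with $K_U\otimes p^*N=0$. Define
\[K_N=p_\sharp(K_U\otimes K_U^\vee).\]
The projection formula gives $K_N\otimes N=0$, so $K_N$ annihilates $\ideal{N}$.

Conversely, suppose that $K_N\otimes M=0$. Then
\[\End(K_U\otimes p^*M)\simeq\Hom(K_U\otimes K_U^\vee\otimes p^*M,\,p^*M)\simeq\Hom(K_N\otimes M,M)=0.\]
So $K_U\otimes p^*M=0$, and at the generic point $\mathrm{Kos}(Q)\otimes M_F=0$. Apply the tt-functor $t_{M(Q)}$. By Proposition~\ref{prop:koszul}(2) we get $t_{M(Q)}(M_F)=0$. This complex is the image of $t_N(M)$ under the functor induced by the fully faithful functor of Proposition~\ref{prop:quadric}. Hence $t_N(M)=0$, and $M\in\ideal{N}$ by Lemma~\ref{lem:weights}.
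\end{proof}

\begin{remark}
The theorem does not follow formally from the existence of a weight structure. Let $\Tilt$ be the category of tilting modules for $\SL_2$ in characteristic $2$. The Steinberg modules generate infinitely many distinct tt-ideals of $\K^b(\Tilt)$. But this category is equivalent to $\D^b(\operatorname{Rep}\SL_2)$, where every nonzero object has zero annihilator.
\end{remark}

A \emph{prime ideal} of $\Chow(k)$ is a proper class $\mathfrak{p}$ of objects which contains $0$, is closed under sums, summands and tensor products with arbitrary Chow motives, and has $\otimes$-multiplicative complement.

\begin{theorem}\label{thm:closed}
\leavevmode
\begin{enumerate}
\item For every $N\in\Chow(k)$, each closed point of $\Spc(\cK(k))$ lies in exactly one of $\supp(N)$ and $\supp(K_N)$.
\item Every prime ideal $\mathfrak{p}$ of $\Chow(k)$ equals $\cP\cap\Chow(k)$ for some closed point $\cP$.
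\item Every $\cP_0\in\Spc(\cK(k))$ specialises to a closed point $\cP$ with $\cP\cap\Chow(k)=\cP_0\cap\Chow(k)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The two supports are disjoint, since $K_N\otimes N=0$. Let $\cP$ be a closed point with $N\in\cP$. If $M\notin\cP$, then $M\notin\ideal{N}$, so $K_N\otimes M\neq0$. By rigidity the objects $K_N^{\otimes r}\otimes M$, for $r\geq0$ and $M\notin\cP$, are all nonzero. A prime disjoint from this multiplicative family is contained in $\cP$, and so equals $\cP$. Therefore $K_N\notin\cP$.

We prove (2) and (3) together. In case (2), let $\mathcal{S}=\Chow(k)\setminus\mathfrak{p}$. In case (3), let $\mathcal{S}=\cK(k)\setminus\cP_0$ and $\mathfrak{p}=\cP_0\cap\Chow(k)$. In both cases $\mathcal{S}$ is multiplicative and does not meet $\ideal{N}$ for any $N\in\mathfrak{p}$; in case (2) this uses Lemma~\ref{lem:weights}.

Let $M\in\mathcal{S}$ and $N_1,\dots,N_r\in\mathfrak{p}$, and put $N=\bigoplus N_i$. Then $K_N\otimes M\neq0$, so some closed point does not contain this object. That point contains $N$, hence every $N_i$. By (1) it contains none of the $K_{N_i}$. It follows that
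\[K_{N_1}\otimes\cdots\otimes K_{N_r}\otimes M\neq0.\]
These objects form a multiplicative family, so some closed point $\cP$ avoids all of them. It is disjoint from $\mathcal{S}$. It contains every $N\in\mathfrak{p}$, because $K_N\otimes N=0$ and $K_N\notin\cP$. This proves both statements.
\end{proof}

\begin{remark}
By (1), the support of a Chow motive is open as well as closed in the subspace of closed points. We do not know whether the closed point in (2) is unique. If it is, the closed points of $\Spc(\cK(k))$ are classified by the prime ideals of $\Chow(k)$.
\end{remark}

\section{A motive without realisations}\label{sec:invisible}

We first isolate the property of the usual targets which prevents them from seeing all motives.

\begin{definition}
A tt-category \textbf{has enough traces} if every dualisable object $X$ has an endomorphism $f$ with $\tr(f)\cdot\id_X=\id_X$. A tt-category is \textbf{classical} if each of its nonzero dualisable objects remains nonzero under some tt-functor to a category with enough traces.
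\end{definition}

\begin{example}\label{ex:traces}
Suppose that a tt-category is semisimple, in the sense that every morphism is a direct sum of an isomorphism and a zero map. Then $\ev:X\otimes X^\vee\to\unit$ satisfies $\ev\circ s\circ\ev=\ev$ for some $s:\unit\to X\otimes X^\vee$. The endomorphism $f$ corresponding to $s$ has $\tr(f)=\ev\circ s$, so $\tr(f)\cdot\id_X=\id_X$. Thus semisimple tt-categories have enough traces.

So do the tt-fields of \cite{BKS19}. There $X\otimes-$ is faithful for $X\neq0$. This functor kills the map $\unit\to\cone(\ev)$, so that map is zero. Hence $\ev$ splits, and $X$ has an endomorphism of trace $1$.
\end{example}

\begin{example}\label{ex:classical}
The following categories are classical.
\begin{enumerate}
\item The quasi-coherent derived category of a commutative ring, a scheme or an algebraic stack. A perfect complex is detected by its fibres at field-valued points.
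\item The bounded derived category of a Tannakian category, by means of a fibre functor.
\item The category of spectra, and more generally of modules over a connective commutative ring spectrum $A$. Base change to $\pi_0A$ is conservative on perfect modules.
\item The isotropic category $\DM_\gm(E/E;\F_p)$ of a flexible field $E$. Its weight complex functor is conservative, and has a semisimple target by \cite{Vis24}; see also \cite[\S4]{Spa26}.
\end{enumerate}
\end{example}

Fix an elliptic curve $C$ over $\Q$ which has no complex multiplication over $\overline{\Q}$. The projector $\pi_1=[\Delta]-[0\times C]-[C\times0]$ defines a summand $V_\Z$ of the integral motive of $C_k$. Let $V\in\Chow(k)$ be its reduction. Write $\Chow_C(k)\subseteq\Chow(k)$ for the full subcategory of summands of sums of Tate twists of the motives $M(C^m)$. It is closed under tensor products and duals.

\begin{lemma}\label{lem:hodge}
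Let $q$ be a power of $2$. Singular homology defines an additive symmetric monoidal functor
\[H_q:\Chow_C(\mathbb{C})\longrightarrow\operatorname{Rep}_{\F_q}\SL_2(\F_q)\]
which takes $V$ to the standard representation. Suppose that $A,N\in\Chow_C(\Q)$ are such that $H_q(N)$ is projective and $H_q(A)$ is not. Then $A_k\notin\ideal{N_k}$.
\end{lemma}
\begin{proof}
The group scheme $\SL_2$ over $\Z$ acts on the lattices $H_*(C^m(\mathbb{C});\Z)=\Lambda^*((\Z^2)^{\oplus m})$, compatibly with the K\"unneth formula and Poincar\'e duality. The Hodge group of $C^m$ is $\SL_2$ over $\Q$, so this group fixes the classes of algebraic cycles. By flatness these classes are invariant under the integral group scheme. Their images with coefficients in $\F_q$ are therefore fixed by $\SL_2(\F_q)$, and correspondences act equivariantly. There are no signs in characteristic $2$, so we obtain the functor $H_q$.

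If $A_k\in\ideal{N_k}$, then $A$ is a summand of $N\otimes N^\vee\otimes A$ over $k$, by Lemma~\ref{lem:weights}. The same then holds over a finitely generated subfield of $k$, and hence over $\mathbb{C}$. Applying $H_q$ shows that $H_q(A)$ is projective, a contradiction.
\end{proof}

Let $\gamma$ denote the cyclic permutation of a triple tensor product. The element $1+\gamma+\gamma^2$ is idempotent modulo $2$. For the rest of this section, put
\[N=(1+\gamma+\gamma^2)\cdot V^{\otimes3}.\]

\begin{lemma}\label{lem:V}
$V\notin\ideal{N}$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:hodge} with $q=4$. Let $x,y$ be the standard basis of $H_4(V)$. A Sylow $2$-subgroup of $\SL_2(\F_4)$ consists of the four elements $u_a$, for $a\in\F_4$, where $u_a(x)=x$ and $u_a(y)=y+ax$. The module $H_4(N)$ is the space of cyclically invariant tensors. It has dimension $4$ and contains $y^{\otimes3}$. We have
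\[\sum_{a\in\F_4}u_a(y^{\otimes3})=\sum_{a\in\F_4}(y+ax)^{\otimes3}=x^{\otimes3}\neq0.\]
Hence $H_4(N)$ is free over the Sylow subgroup, and so it is projective. The module $H_4(V)$ has dimension $2$, so it is not projective.
\end{proof}

\begin{theorem}\label{thm:invisible}
Let $R$ be $\F_2$ or $\Z$. There is a nonzero $M\in\DM_\gm(k;R)$ which is killed by every tt-functor from $\DM_\gm(k;R)$ to a classical tt-category.
\end{theorem}
\begin{proof}
Write $V_R$ for $V$ or $V_\Z$, according to $R$. We claim that there is $K\in\DM_\gm(k;R)$ with
\begin{equation}\label{eq:three}
2\cdot\id_K=0,\qquad \id_K\otimes(1+\gamma+\gamma^2)=0\ \text{ on }K\otimes V_R^{\otimes3},\qquad K\otimes V_R\neq0.
\end{equation}
For $R=\F_2$, take $K=K_N$ and use Theorem~\ref{thm:annihilator} and Lemma~\ref{lem:V}. For $R=\Z$, take the image of $K_N$ under restriction of coefficients. This functor is additive and conservative. It preserves geometric motives, since it takes the reduction of $X$ to the cone of $2\cdot\id_X$. It also satisfies the projection formula, so \eqref{eq:three} persists.

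Put $M=K\otimes V_R$. It is enough to show that $\Phi(M)=0$ when the target of $\Phi$ has enough traces. The object $X=\Phi(V_R)$ is dualisable. Choose $f\in\End(X)$ with $\tr(f)\cdot\id_X=\id_X$. By \eqref{eq:three}, the endomorphism
\[\id_{\Phi(K)}\otimes\big((1+\gamma+\gamma^2)\circ f^{\otimes3}\big)\]
is zero. Taking the partial trace over $X^{\otimes3}$ gives
\[\big(\tr(f)^3+2\tr(f^3)\big)\cdot\id_{\Phi(K)}=0.\]
So $\tr(f)^3$ acts as zero on $\Phi(K)$. It acts as the identity on $X$. On $\Phi(M)=\Phi(K)\otimes X$ it therefore acts both as zero and as the identity, whence $\Phi(M)=0$.
\end{proof}

In view of Examples~\ref{ex:traces} and~\ref{ex:classical}, this proves Theorem~\ref{intro:A}. Applied to the points of $\supp(M)$, it gives the following.

\begin{cor}
Let $R$ be $\F_2$ or $\Z$. No family of tt-functors from $\DM_\gm(k;R)$ to classical tt-categories is jointly conservative. The spectrum $\Spc(\DM_\gm(k;R))$ has a nonempty closed subset none of whose points is the kernel of a tt-functor to a tt-field.
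\end{cor}

This contrasts with the isotropic Artin--Tate categories of \cite{Spa26}, where the unique point is the kernel of a functor to a tt-field.

\section{The higher Verlinde categories}

A \emph{symmetric tensor category} over a field $\kappa$ is a $\kappa$-linear abelian rigid symmetric monoidal category with $\End(\unit)=\kappa$, in which objects have finite length. Its tensor product is exact and has no zero divisors. We take $\kappa$ to be algebraically closed of characteristic $2$, and recall the following facts.

\begin{enumerate}
\item The category $\Tilt$ of tilting modules for $\SL_2$ over $\kappa$ is the additive idempotent completion of the Temperley--Lieb category with loop value $0$. The symmetry on the square of the generator is $\id+\coev\circ\ev$. See \cite{BEO23}.
\item The Steinberg module $\St_n$ has dimension $2^n$. It is the summand of $\St_1^{\otimes(2^n-1)}$ cut out by an idempotent $\epsilon_n$ of the Temperley--Lieb algebra, which can be chosen over $\F_2$. It is projective over $\SL_2(\F_{2^n})$. This use of the finite group is taken from \cite[\S4.4]{BE19}.
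\item The nonzero proper tensor ideals of morphisms of $\Tilt$ are the ideals $\mathcal{I}_1\supsetneq\mathcal{I}_2\supsetneq\cdots$, where $\mathcal{I}_n$ is generated by the identity of $\St_n$ \cite{Cou18}.
\item The category $\Ver_{2^n}$ is the abelian envelope of $\Tilt/\mathcal{I}_n$: a faithful $\kappa$-linear symmetric monoidal functor from $\Tilt/\mathcal{I}_n$ to a symmetric tensor category extends to an exact one on $\Ver_{2^n}$. Every such exact functor is the embedding of a tensor subcategory \cite{BE19,BEO23,Cou21}.
\end{enumerate}

The diagonal of $C$ gives duality maps $\coev:T\{1\}\to V\otimes V$ and $\ev:V\otimes V\to T\{1\}$, with $\ev\circ\coev=-2=0$. So the Temperley--Lieb algebra on $r$ strands acts on $V^{\otimes r}$. We need to know that this action is compatible with the symmetry modulo rational equivalence.

\begin{lemma}\label{lem:skein}
The symmetry $\sigma$ of $V\otimes V$ equals $\id+\coev\circ\ev$ in $\Chow(k)$.
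\end{lemma}
\begin{proof}
By Manin's identity principle we may compute with operators on Chow groups, after taking the product with an arbitrary smooth projective variety. Factor the addition map $\mu$ as
\[C^2\xrightarrow{\ p\ }\operatorname{Sym}^2C\xrightarrow{\ s\ }C.\]
Here $s$ is a $\PP^1$-bundle, with a section consisting of the divisors which contain $0$. The class $\xi$ of this section satisfies $p^*\xi=[0\times C]+[C\times0]$, and therefore $s_*(\xi^2)=[0]$. The projective bundle formula gives
\[\id=s^*s_*\,\xi+\xi\,s^*s_*-s^*\,[0]\,s_*,\]
where a class stands for multiplication by that class. Put $\xi'=p^*\xi$. Since $p^*p_*=\id+\sigma$, we obtain
\[\id+\sigma=\mu^*\mu_*\,\xi'+\xi'\,\mu^*\mu_*-\mu^*\,[0]\,\mu_*.\]
The projector $\pi_1$ composes to zero, on either side, with multiplication by $[0]$. So the first two terms vanish on the summand $V\otimes V$. The last term is the correspondence $[\Delta^-]\times[\Delta^-]$, where $\Delta^-=\mu^{-1}(0)$. If $x$ is a Weierstrass coordinate on $C$, then
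\[\operatorname{div}(x_1-x_2)=\Delta+\Delta^--2(0\times C)-2(C\times0).\]
Hence $[\Delta^-]=[\Delta]$ in $\Ch(C^2)$, and the last term induces $\coev\circ\ev$.
\end{proof}

For $n\geq1$ put $N_n=\epsilon_n\cdot V^{\otimes(2^n-1)}$, and for $n\geq2$ define
\[M_n=K_{N_n}\otimes N_{n-1}\in\cK(k).\]

\begin{theorem}\label{thm:verlinde}
The motive $M_n$ is nonzero. Let $\mathcal{A}$ be a symmetric tensor category over $\kappa$, and let $\Phi:\cK(k)\to\D^b(\mathcal{A})$ be a tt-functor such that $\Phi(T\{1\})$ is a shift of $\unit$. If $\Phi(M_n)\neq0$, then $\Ver_{2^n}$ is a tensor subcategory of $\mathcal{A}$.
\end{theorem}
\begin{proof}
Take $q=2^n$ in Lemma~\ref{lem:hodge}. The module $H_q(N_n)=\St_n$ is projective. The module $H_q(N_{n-1})=\St_{n-1}$ is not, as its dimension is not divisible by the order $2^n$ of a Sylow $2$-subgroup. So $N_{n-1}\notin\ideal{N_n}$, and $M_n\neq0$ by Theorem~\ref{thm:annihilator}.

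Let $H:\cK(k)\to\mathcal{A}$ be the total cohomology of $\Phi$. It is symmetric monoidal, because the tensor product of $\mathcal{A}$ is exact and the characteristic is $2$. Suppose that $\Phi(M_n)\neq0$. Then $H(K_{N_n})$ and $H(N_{n-1})$ are nonzero. As $K_{N_n}\otimes N_n=0$, it follows that $H(N_n)=0$.

Fix an isomorphism $H(T\{1\})\simeq\unit$. By (1) and Lemma~\ref{lem:skein}, the object $H(V)$ determines a $\kappa$-linear symmetric monoidal functor $\Tilt\to\mathcal{A}$ taking $\St_r$ to $H(N_r)$ for every $r$. It kills $\St_n$ but not $\St_{n-1}$, so by (3) its kernel is exactly $\mathcal{I}_n$. Now (4) gives the required embedding.
\end{proof}

\begin{remark}
The only invertible object of $\Ver_{2^r}$ is the unit, and this category has $2^{r-1}$ simple objects \cite{BE19}. So $M_n$ is killed by every tt-functor to $\D^b(\Ver_{2^r})$ with $r<n$. In particular, a family of realisations with values in Verlinde categories of bounded level is never conservative. We do not know whether there is a conservative family once all levels are allowed.
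\end{remark}

\end{document}
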